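\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bW}{\overline{W}}
\newcommand{\proof}{\noindent{\bf Proof.\ }}
\newcommand{\qed}{\ \ \rule{1ex}{1ex}\medskip}

\begin{document}
\title{Shortest Routes in the Preferential Attachment Network}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take the $n$-vertex preferential attachment graph with $m\ge2$ edges per vertex and degree exponent greater than $3$, and give its edges i.i.d.\ positive lengths with an arbitrary law. We find the asymptotic distribution of the distance between two random vertices. It has bounded fluctuations around a multiple of $\log n+\frac32\log\log n$. This includes the graph distance, previously known to first order. For non-arithmetic lengths we also find limit laws for the number of edges and for the oldest vertex on the shortest route.
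\end{abstract}

{\bf MSC2020 subject classification.} 05C80, 60C05, 60J80, 60K35.

\section{Introduction}

Give the edges of a connected graph positive lengths. Call a self-avoiding path between two specified vertices a {\em route}, and call the length of a shortest route their {\em distance}. In a random $n$-vertex network, let $D_n$ be the distance between two independent uniform vertices.

In several classical models the law of $D_n$ has the form
\begin{equation}
\Pr(D_n>t)\approx \Ex\exp\left(-cWW'e^{\lambda t}/n\right). \label{classical}
\end{equation}
Here $\lambda$ is the growth rate of the branching process that describes the network near a vertex, and $W,W'$ are independent copies of its martingale limit. See \cite{J} for the complete graph with exponential lengths, \cite{HHV} for graph distance in the configuration model with finite-variance degrees, and \cite{BHH} for that model with continuous random lengths.

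The corresponding problem for preferential attachment has remained open, and we solve it here for the standard sequential model with finite-variance degrees. It turns out that (\ref{classical}) is false there: $n$ must be replaced by $n(\log n)^{3/2}$.

\subsection{The preferential attachment network}

Fix an integer $m\ge2$ and a real $\delta>0$. Start with $m$ edges from vertex $2$ to vertex $1$. Each later vertex $v=3,\ldots,n$ sends out $m$ edges, one at a time, and each edge chooses its target $u<v$ with probability proportional to $\delta$ plus the current degree of $u$. This is the sequential model of \cite{BBCS}, called model (d) in \cite{H}. Its degree exponent is $3+\delta/m$. Routes may cross edges in either direction. The edge-lengths are independent copies of a random variable $\xi\in(0,\infty)$, independent of the graph, and $\xi\equiv1$ gives graph distance.

Graph distances are of order $\log n/\log\log n$ when $\delta=0$ \cite{BR} and of order $\log\log n$ when $\delta<0$ \cite{DHH,DMM}. For $\delta>0$, Dommers, van der Hofstad and Hooghiemstra \cite{DHH} showed that the order is $\log n$. The closest earlier work is that of van der Hofstad and Zhu \cite{HZ}, who proved by path counting that the typical graph distance is $(1+o(1))\log_\nu n$, where
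\[
\nu=\frac2\delta\left(m(m+\delta)+\sqrt{m(m-1)(m+\delta)(m+\delta+1)}\right).
\]
This constant was identified in the study of percolation \cite{HHR}. The diameter has the same first-order behavior \cite{DGLZ}. Random lengths were treated for $\delta<0$ in \cite{JK}. For $\delta>0$ we know of no earlier result giving the second term of the graph distance, or the first-order constant with random lengths.

\subsection{The main results}

Put $\alpha=m+\delta$, $\beta=2m+\delta$, $\chi=\alpha/\beta$, and
\[
a=\chi-\tfrac12,\qquad A=m\chi,\qquad B=\frac{\sqrt{m(m-1)\alpha(\alpha+1)}}{\beta},\qquad \theta=\frac{A-B}{A+B}.
\]
Then $0<a<\frac12$, $0<\theta<1$ and $\nu=(A+B)/a>1$. Define $\lambda>0$ by $\nu\,\Ex e^{-\lambda\xi}=1$. Let $\mu$ and $\sigma^2$ be the mean and variance of the tilted law $\nu e^{-\lambda t}\Pr(\xi\in dt)$. After a change of scale, $\xi$ is either non-arithmetic or arithmetic with span $1$. Set $J=1/(\lambda\mu)$ in the first case and $J=1/(\mu(1-e^{-\lambda}))$ in the second, and
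\[
c=\frac{(\lambda\mu)^{3/2}J}{4\nu\sqrt{\pi(1-\theta)}},\qquad
t_n=\frac1\lambda\left(\log n+\frac32\log\log n\right).
\]
Let $W,W'$ be independent copies of the martingale limit defined in section \ref{sec-tree}. It satisfies $0<W<\infty$ a.s.

\begin{Theorem}\label{T1}
As $n\to\infty$,
\[
\sup_t\left|\Pr(D_n>t)-\Ex\exp\left(-\frac{cWW'e^{\lambda t}}{n(\log n)^{3/2}}\right)\right|\to0,
\]
where $t$ ranges over the reals in the non-arithmetic case and over the integers in the arithmetic case. In particular $D_n-t_n$ is tight.
\end{Theorem}

\begin{Corollary}
The graph distance between two uniform vertices is
\[ \log_\nu n+\tfrac32\log_\nu\log n+O(1)\quad\mbox{in probability.} \]
\end{Corollary}

Now choose a shortest route by any rule. Let $H_n$ be its number of edges and $V_n$ its oldest (smallest) vertex. Put $\sigma_0^2=2/(a^2(1-\theta))$.

\begin{Theorem}\label{T2}
If $\xi$ is non-arithmetic, then
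\[
\left(\lambda(D_n-t_n),\ \frac{H_n-t_n/\mu}{\sqrt{\sigma^2t_n/\mu^3}},\ \frac{\log(n/V_n)}{\sigma_0\sqrt{t_n/\mu}}\right)
\stackrel{d}{\to}
\left(\log\frac{\mathcal E}{cWW'},\ \mathcal N,\ \mathcal M\right).
\]
Here $\mathcal E$ is Exponential$(1)$, $\mathcal N$ is standard normal, $\mathcal M$ is the maximum of a standard Brownian excursion, and $\mathcal E,\mathcal N,\mathcal M,W,W'$ are independent.
\end{Theorem}

Thus a typical shortest route stays far from the hubs: its oldest vertex is $n\exp(-O(\sqrt{\log n}))$.

\subsection{A heuristic argument}

Our starting point is the method by which Aldous and Bhamidi \cite{AB} studied edge flows in the complete graph. They calculate the intensity of {\em specified} paths and never condition on a path being shortest. The neighborhoods at the two ends of a long path enter only through the product of their growth constants, and the competing paths form a Cox process directed by that product.

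To apply this here, call $x_v=\log(n/v)$ the {\em height} of vertex $v$. An edge between $u$ and $v$ has probability of order $(uv)^{-1/2}e^{-a|x_u-x_v|}$. Each interior vertex $v$ of a path therefore receives a factor $1/v$, which turns a sum over $v$ into an integral over heights. So the mean number of $k$-edge routes is $\nu^k/n$ times a transition density of a driftless random walk. This walk starts and ends at bounded height. It must also stay nonnegative, because no vertex is younger than $n$. Such an excursion costs $k^{-3/2}$, and $k$ is of order $\log n$. The same ballot factor produces Bramson's correction for branching Brownian motion \cite{B}.

In \cite{AB} the Cox process comes from the collision of two growing clusters, at a rate proportional to the product of their sizes. Here that rate depends on the whole height profile of each cluster, and $W$ has infinite variance. We therefore expose only $r$ generations at each end and count the paths between them. The tools are
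\begin{itemize}
\item the P\'olya urn representation of \cite{BBCS} (section \ref{sec-prelim});
\item an exact formula for a killed persistent random walk (section \ref{sec-walk});
\item a martingale built from its harmonic function (section \ref{sec-tree});
\item a truncation under which overlapping paths are rare (sections \ref{sec-trunc} and \ref{sec-overlap}).
\end{itemize}
Viewing preferential attachment neighborhoods as killed branching random walks goes back to Dereich and M\"orters \cite{DM}. Poisson approximation of path counts given the two end neighborhoods was used for Erd\H{o}s--R\'enyi graphs in \cite{DSS}.

\section{Proofs}

Throughout, $C$ and $c_1$ are positive constants that may change from line to line.

\subsection{Preliminaries}\label{sec-prelim}

Call the $m$ outgoing edges of a vertex $v\ge2$ its {\em slots}. Take independent variables $\Gamma_u\sim$ Gamma$(\alpha)$ for $u\ge1$ and $\Gamma'_u\sim$ Gamma$(\beta u-2m-\alpha)$ for $u\ge2$, and let $\GG$ be the $\sigma$-field they generate. Put $\psi_1=1$ and $\psi_u=\Gamma_u/(\Gamma_u+\Gamma'_u)$. The P\'olya urn representation (\cite[Theorem 2.1]{BBCS}; see also \cite[Chapter 5]{H}) constructs the graph as follows. Given $\GG$, the slots choose their targets independently, and a slot of $v$ chooses $u<v$ with probability
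\[ p(v,u)=\psi_u\prod_{u<i<v}(1-\psi_i). \]
Call $Y_u=\Gamma_u/\beta$ the {\em strength} of $u$, so that $m\Ex Y_u=A$ and $m(m-1)\Ex Y_u^2=B^2$. Define
\begin{equation}
\hat p(v,u)=Y_u\,u^{\chi-1}v^{-\chi}=Y_u\,(uv)^{-1/2}e^{-a|x_u-x_v|}. \label{phat}
\end{equation}

\begin{Lemma}\label{LK}
There is an a.s.\ finite $\GG$-measurable $K$ such that $|\log(p(v,u)/\hat p(v,u))|\le Ku^{-1/3}$ for all $1\le u<v<\infty$.
\end{Lemma}
\proof
By Borel--Cantelli, $\Gamma_u+\Gamma'_u=\beta u+O(u^{2/3})$ a.s., so $\log(u\psi_u/Y_u)=O(u^{-1/3})$. The independent variables $d_i=\log(1-\psi_i)+\chi/i$, $i\ge2$, have mean and variance $O(i^{-2})$. Hence $\sum i^{1/3}d_i$ converges a.s., and summation by parts gives $\sup_v|\sum_{u<i<v}d_i|=O(u^{-1/3})$. Finally $\sum_{u<i<v}1/i=\log(v/u)+O(1/u)$. \qed

Put $\Omega_n=\{K\le\log\log n\}$, so that $\Pr(\Omega_n)\to1$.

Let $S_k$ be a sum of $k$ independent copies of $\xi$. Write $\widehat\Pr,\widehat\Ex$ when the summands have the tilted law, which has exponential moments near $0$. With $f(y)=e^{-\lambda y}\ind\{y\ge0\}$, define
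\[
R_k(t)=e^{-\lambda t}\nu^k\Pr(S_k\le t)=\widehat\Ex f(t-S_k)\le1 .
\]
Let $\Phi$ be the standard normal distribution function.

\begin{Lemma}\label{Lren}
(a) $R(t)=\sum_{k\ge0}R_k(t)$ is bounded, and tends to $J$ as $t\to\infty$ (through integers in the arithmetic case).\\
(b) For each $\eps>0$ there is $c_1>0$ such that $R_k(t)\le e^{-c_1(k+t)}$ whenever $t>0$ and $|\mu k-t|\ge\eps t$.\\
(c) If $\xi$ is non-arithmetic and $k(t)=t/\mu+(y+o(1))\sqrt{\sigma^2t/\mu^3}$ is an integer, then $\sum_{k\le k(t)}R_k(t)\to J\Phi(y)$.
\end{Lemma}
\proof
Part (a) is the key renewal theorem. For (b), when $\mu k\ge(1+\eps)t$ apply Chernoff's bound to $\widehat\Pr(S_k\le t)$. When $\mu k\le(1-\eps)t$ use $f(y)\le e^{-\eta y}$ with $\eta>0$ small. For (c), note that $\sum_{k>k(t)}R_k(t)=\widehat\Ex R(t-S_{k(t)+1})$. Since $R$ vanishes on $(-\infty,0)$, part (a) and the central limit theorem show that this tends to $J(1-\Phi(y))$. \qed

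\subsection{A persistent random walk}\label{sec-walk}

Let $X_k=X_{k-1}+s_kE_k$, where the $E_k$ are independent exponentials of rate $a$. The directions $s_k=\pm1$ form an independent Markov chain in which $s_{k+1}=s_k$ with probability $(1+\theta)/2=A/(A+B)$.

The process $X_k+\theta s_k/(a(1-\theta))$, $k\ge1$, is a martingale, and its increments are bounded in absolute value by $E_k+C$. So for some $C_0$,
\begin{equation}
\Ex e^{\eta(X_k-X_0)}\le C_0e^{C_0\eta^2k},\qquad 0\le\eta\le a/2. \label{mgf}
\end{equation}
Taking $\eta$ small, we see that if $X_0$ is bounded and $k=O(\log n)$, then
\begin{equation}
\Pr\left(\max_{i\le k}X_i\ge\tfrac14\log n\right)=O(n^{-c_1}). \label{high}
\end{equation}

Kill the walk when it becomes negative, and put
\[ \KK\phi(x,s)=\Ex\left[\phi(X_1,s_2)\ind\{X_1\ge0\}\mid X_0=x,\ s_1=s\right]. \]
Direct integration shows that $\KK h=h$ for
\[ h(x,s)=a(1-\theta)x+1+s. \]
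Given $X_0=x$ and $s_1=s$, let $q_k(x,s;x',s')$ be the density of $X_k$ at $x'$ on the event that the walk survives and $s_k=-s'$. Then $q_k\le a$, and reversing the walk shows that $q_k$ is symmetric in the pairs $(x,s)$ and $(x',s')$. Define $q_k^M$ in the same way for the walk killed also above $M$. Recall \cite{Ch} that
\[ \Theta(b):=\Pr(\mathcal M\le b)=1-2\sum_{j\ge1}(4j^2b^2-1)e^{-2j^2b^2}. \]

\begin{Lemma}\label{Lwalk}
(a) $q_k(x,s;x',s')\le C(1+x)(1+x')k^{-3/2}$ for all $k\ge1$ and $x,x'\ge0$.\\
(b) As $k\to\infty$, uniformly for bounded $x,x'$,
\[ k^{3/2}q_k(x,s;x',s')\to\frac{a\,h(x,s)h(x',s')}{4\sqrt{\pi(1-\theta)}}. \]
(c) If $M/(\sigma_0\sqrt k)\to b\in(0,\infty)$, then (b) holds for $q_k^M$ with the limit multiplied by $\Theta(b)$.
\end{Lemma}
\proof
By symmetry, and continuity of $q_k$ for $k\ge2$, it suffices to treat $x<x'$. Fix $x',s'$ and $0<z<1$, and put $G(x,s)=\sum_{k\ge1}z^kq_k(x,s;x',s')$. Let $U=G(\cdot,+)+G(\cdot,-)$ and $V=G(\cdot,+)-G(\cdot,-)$. Conditioning on the first step and differentiating gives
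\begin{equation}
U'=a(1-\theta z)V,\qquad V'=a(1-z)U\qquad(x\ne x'). \label{ode}
\end{equation}
At $x'$ the term $zq_1$ makes $U$ jump by $azs'$ and $V$ by $-az$. Also $G(0,-)=0$, and $G$ is bounded. These conditions determine $G$. Write
\[
\zeta=\sqrt{\frac{1-z}{1-\theta z}},\qquad \kappa=a\sqrt{(1-z)(1-\theta z)},\qquad
\Psi(x,s)=\kappa x+(1+s)\,{\rm artanh}\,\zeta .
\]
The solutions of (\ref{ode}) that vanish at $(0,-)$ are the multiples of $\sinh\Psi$, and those bounded at infinity are the multiples of $e^{-\Psi}$. Matching the jumps gives
\begin{equation}
G(x,s)=\frac{az(1-\zeta^2)}{2\zeta}\,\sinh\Psi(x,s)\ e^{-\Psi(x',s')},\qquad x<x'. \label{green}
\end{equation}

Fix $1<z_0<(1+1/\theta)/2$. In the disc $|z|\le z_0$ slit along $[1,z_0]$, both $\zeta$ and $\kappa$ are analytic with positive real part. So (\ref{green}) extends analytically to the slit disc, and it is bounded on $|z|=z_0$ uniformly in $x<x'$. On the slit, $\zeta$ and $\Psi$ are imaginary. Cauchy's formula now gives
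\[
q_k=\frac1\pi\int_1^{z_0}\frac{az(1+|\zeta|^2)}{2|\zeta|}\,\sin|\Psi(x,s)|\,\sin|\Psi(x',s')|\,\frac{dz}{z^{k+1}}+O(z_0^{-k}).
\]
Here $|\Psi(x,s)|\le C|\zeta|(1+x)$ and $|\zeta|\le C\sqrt{z-1}$, which proves (a). As $z\downarrow1$ we have $|\Psi(x,s)|/|\zeta|\to h(x,s)$ and $|\zeta|\sim\sqrt{(z-1)/(1-\theta)}$. Since $\int_1^{z_0}\sqrt{z-1}\,z^{-k-1}dz\sim\frac12\sqrt\pi\,k^{-3/2}$, part (b) follows.

For (c), the generating function $G^M$ of $q^M_k$ satisfies the same equations on $[0,M]$, with $G^M(M,+)=0$. So $G-G^M$ is a multiple of $\sinh\Psi$. Evaluating at $(M,+)$ by symmetry and (\ref{green}), we find
\[
G-G^M=\frac{az(1-\zeta^2)}{\zeta}\ \frac{\sinh\Psi(x,s)\,\sinh\Psi(x',s')}{e^{2\Psi(M,+)}-1}.
\]
Use the standard contour of singularity analysis \cite{FO}: an arc of $|z-1|=1/k$, the rays $\arg(z-1)=\pm\pi/4$, and an arc of $|z|=z_0$. On this contour ${\rm Re}\,\Psi(M,+)\ge M\,{\rm Re}\,\kappa$ is bounded away from $0$, so $G-G^M=O(|1-z|^{1/2})$. Substitute $z=1-u/k$, under which $\Psi(M,+)\to b\sqrt{2u}$. Dominated convergence gives
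\[
k^{3/2}(q_k-q_k^M)\to\frac{a\,h(x,s)h(x',s')}{\sqrt{1-\theta}}\ \sum_{j\ge1}\frac1{2\pi i}\int\sqrt u\,e^{-2jb\sqrt{2u}}\,e^u\,du,
\]
with the integrals taken along a Hankel contour. By Laplace inversion the $j$th term is $(8j^2b^2-2)e^{-2j^2b^2}/(4\sqrt\pi)$, which proves (c). \qed

\subsection{The P\'olya point tree and a martingale}\label{sec-tree}

The local limit of the graph \cite{BBCS} is the following branching process. Each individual $v$ has a height $x_v$, a strength $Y_v$ and a number $f_v$ of free slots. The root has Exponential$(1)$ height, an independent strength distributed as Gamma$(\alpha)/\beta$, and $m$ free slots. Individual $v$ independently has
\begin{itemize}
\item $f_v$ {\em older} children, each with height $x_v$ plus an exponential of rate $\chi$, the size-biased strength Gamma$(\alpha+1)/\beta$, and $m$ free slots;
\item {\em younger} children at the points of a Poisson process of intensity $mY_ve^{(1-\chi)(x_v-x)}dx$ on $(0,x_v)$, each with strength Gamma$(\alpha)/\beta$ and $m-1$ free slots.
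\end{itemize}
Give the edges i.i.d.\ lengths distributed as $\xi$, and let $L(v)$ be the length of the path from the root to $v$.

Put $\rho=B/(m(m-1))$. For a strength $Y\sim$ Gamma$(\alpha)/\beta$ we then have
\begin{equation}
m\Ex Y=A,\qquad \Ex Y^2=B\rho,\qquad m(m-1)=B/\rho. \label{turn}
\end{equation}
Define $e_v(+)=f_v\rho^{1/2}$ and $e_v(-)=Y_v\rho^{-1/2}$. For a function $\phi(x,s)\ge0$, write
\[ \phi[v]=e^{x_v/2}\sum_{s=\pm}e_v(s)\phi(x_v,s). \]
By (\ref{turn}), the mean of $\sum\phi[v']$ over the older children ($s=+$), or over the younger children ($s=-$), equals
\[ e^{x_v/2}e_v(s)\int_0^\infty e^{-ay}\,\ind\{x_v+sy\ge0\}\,\bigl(A\phi(x_v+sy,s)+B\phi(x_v+sy,-s)\bigr)\,dy. \]
Adding the two cases gives
\begin{equation}
\Ex\Bigl(\sum_{v'\text{ child of }v}\phi[v']\Bigm|x_v,Y_v,f_v\Bigr)=\nu\,(\KK\phi)[v]. \label{many}
\end{equation}
Write $|v|$ for the generation of $v$. Since $\KK h=h$ and $\nu\Ex e^{-\lambda\xi}=1$, the process
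\[ W_r=\sum_{|v|=r}e^{-\lambda L(v)}h[v] \]
is a nonnegative martingale with finite mean. Its limit is the $W$ of Theorem \ref{T1}.

Fix $\eta\in(0,a/2)$ so small that $e^{-2\gamma}:=e^{C_0\eta^2}\,\widehat\Ex e^{-\eta\lambda\xi}<1$. Define
\[
\omega(v)=e^{-\lambda L(v)}e^{x_v/2}(1+x_v)(1+Y_v),\qquad
\omega_*(v)=e^{-(1+\eta)\lambda L(v)}e^{(1/2+\eta)x_v}(1+Y_v)^2,
\]
and note that $e^{-\lambda L(v)}h[v]\le C\omega(v)$ and $\omega^{1+\eta}\le C\omega_*$. Let $\bW_r$ and $Z_r$ be the sums of $\omega$ and $\omega_*$ over generation $r$.

\begin{Lemma}\label{Ltree}
We have $\Ex\bW_r\le C$ and $\Ex Z_r\le Ce^{-2\gamma r}$, and $W>0$ a.s.
\end{Lemma}
\proof
Given that $v$ is an older or a younger child, $Y_v$ is independent of $(x_v,L(v))$ and has all moments. So powers of $1+Y_v$ change the means of these sums only by constant factors. Since $f_v\ge1$, we have $h[v]\ge c_1e^{x_v/2}(1+x_v)$, and thus $\Ex\bW_r\le C\Ex W_r$. Iterating (\ref{many}) with $\phi(x,s)=e^{\eta x}$ and using (\ref{mgf}) gives
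\[ \Ex(Z_r\mid\text{root})\le Ce^{-2\gamma r}\omega_*(\text{root}). \]
The right side is integrable because $\frac12+\eta<1$.

Consider the contribution to $W_{r+1}$ from the children of one individual $v$. It is a sum of at most $m$ terms and a Poisson sum. A Poisson sum of nonnegative terms satisfies $\Ex(\sum y_i)^{1+\eta}\le\Ex\sum y_i^{1+\eta}+(\Ex\sum y_i)^{1+\eta}$, by Mecke's formula. So the contribution has conditional $(1+\eta)$th moment at most $C\omega_*(v)$. The von Bahr--Esseen inequality \cite{BE} says that $\Ex|\sum\Delta_i|^{1+\eta}\le2\sum\Ex|\Delta_i|^{1+\eta}$ for independent centered $\Delta_i$, and it gives
\[ \Ex(|W_{r+1}-W_r|^{1+\eta}\mid\text{root})\le Ce^{-2\gamma r}\omega_*(\text{root}). \]
Therefore $\Ex(W\mid\text{root})=h[\text{root}]$ and $\Ex(W^{1+\eta}\mid\text{root})\le C\omega_*(\text{root})$, whatever the state of the root.

By H\"older's inequality, the subtree of a younger child of height at most $1$ has a positive limit with probability at least $c_1$. Follow an infinite line of older children from the root. The heights tend to infinity, and each member above height $1$ has a younger child of height at most $1$ with probability at least $c_1$, independently given the heights. So there are infinitely many such subtrees, and a.s.\ one of them has a positive limit. \qed

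\subsection{Local structure at the two ends}\label{sec-local}

Let $o,o'$ be the two uniform vertices, and fix $r\ge1$. Call a vertex {\em inner} if its graph distance from $\{o,o'\}$ is less than $r$. Expose every edge that meets an inner vertex, together with its slot, its length and the strengths of its ends. Call this information $\BB$.

Let $\CC_N$ be the event that $\BB$ consists of two disjoint trees, rooted at $o$ and $o'$, in which the number of vertices and all heights, strengths and lengths are at most $N$. Write $\partial,\partial'$ for the $r$th generations of the two trees. For $u$ in these sets, $f_u$ is the number of unexposed slots of $u$. In the finite graph, $W_r,\bW_r,Z_r$ and $W'_r,\bW'_r,Z'_r$ denote the sums of section \ref{sec-tree} taken over $\partial$ and $\partial'$.

From now on, $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and may depend on $r$ and $N$. The constants $C$ do not depend on $r$, $N$ or $n$.

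\begin{Lemma}\label{Llocal}
(a) $\lim_N\liminf_n\Pr(\CC_N)=1$, and the two marked trees converge in distribution to the first $r$ generations of two independent P\'olya point trees.\\
(b) Replacing the strengths outside $\BB$ by fresh i.i.d.\ copies changes the joint law of $\BB$ and $(Y_v)_{v\le n}$ by $o(1)$ in total variation.\\
(c) Given $\GG$ and $\BB$, on $\Omega_n\cap\CC_N$, the unexposed slots are independent and carry independent lengths distributed as $\xi$. Such a slot of $v$ chooses a given non-inner $u<v$ with probability $p(v,u)(1+O(1/n))$.
\end{Lemma}
\proof
Prescribe the labels and slots of the two trees. Given $\GG$ and the roots, this configuration occurs when the prescribed slots have the prescribed targets and every other slot avoids the inner vertices. These are conditions on separate slots, and each avoidance has probability $1-O(1/n)$. This proves (c).

On $\Omega_n$, for configurations allowed by $\CC_N$, Lemma \ref{LK} shows that the conditional probability of the configuration given $\GG$ is uniformly $1+o(1)$ times
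\begin{equation}
n^{-2}\prod_{\text{edges}}\hat p(v,u)\prod_{u\text{ inner}}\exp\left(-mY_u\int_0^{x_u}e^{(1-\chi)y}dy\right). \label{lik}
\end{equation}
If the trees have $j$ vertices in all, then (\ref{lik}) is $O(n^{-j})$. Its sum over the allowed configurations is therefore bounded by a non-random constant, so $\Omega_n^c$ contributes $o(1)$. Thus on $\CC_N$ the joint law of the configuration and all strengths is within $o(1)$ of the measure with density (\ref{lik}) relative to i.i.d.\ strengths.

As in \cite{BBCS}, the sums over labels are Riemann sums. An older child $u$ of $v$ contributes $Y_ue^{-\chi(x_u-x_v)}dx_u$, and a younger child $v$ of $u$ contributes $mY_ue^{(1-\chi)(x_u-x_v)}dx_v$. The exponentials in (\ref{lik}) are the Poisson void probabilities. So the limit is the law of two independent trees, restricted to $\CC_N$. Letting $N\to\infty$ gives (a). Since (\ref{lik}) involves no strength outside $\BB$, it also gives (b). \qed

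A {\em path} will mean a sequence of distinct vertices with a choice of distinct slots for its edges, whether or not it is present in the graph. Its {\em weight} $w(\pi)$ is the product of $\hat p$ over its edges. Call a path {\em young} if it has at most $2t_n/\mu$ edges and all its vertices are at least $n^{2/3}$.

A {\em link} is a path between two distinct vertices of $\partial\cup\partial'$ that uses unexposed slots and has its interior vertices outside $\BB$. A link is {\em regular} if it is young and has at least $t_n/(2\mu)$ edges.

Each vertex is the target of at most two edges of a path. So by Lemmas \ref{LK} and \ref{Llocal}(c), on $\Omega_n\cap\CC_N$ a $k$-edge link satisfies
\begin{equation}
\Pr(\pi\text{ is present}\mid\GG,\BB)=w(\pi)\exp\bigl(O(k^{2/3}\log\log n)\bigr). \label{crude}
\end{equation}
For regular links the last factor is uniformly $1+o(1)$. The same is true of the union of two regular links, with shared edges counted once, unless they assign different targets to one slot.

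\subsection{The mean weight of paths}

For a set $F$ of vertices, let $\Ex_F$ denote the average over i.i.d.\ strengths outside $F$ and over fresh edge-lengths. Write $\Ex_*$ when $F$ is the vertex set of $\BB$. Take distinct $v,v'\in F$, with given strengths and with $f_v,f_{v'}\le m$ slots available, and define
\[
Q_k(v,v')=\frac{\nu^{k-1}}{a\sqrt{vv'}}\sum_{s,s'}e_v(s)e_{v'}(s')\,q_k(x_v,s;x_{v'},s').
\]

\begin{Lemma}\label{Lsum}
Consider $\sum\Ex_Fw(\pi)$ over $k$-edge paths from $v$ to $v'$ with interior outside $F$.\\
(a) The sum is at most $CkQ_k(v,v')$. This remains true when both the paths and the walk defining $q_k$ are required to exceed a given height.\\
(b) For large $n$, the sum over young paths is at most $2Q_k(v,v')$.\\
(c) On $\CC_N$, with $F$ the vertex set of $\BB$ and $k\le2t_n/\mu$, the sum over young paths is $Q_k(v,v')+O(\nu^kn^{-1-c_1})$. This remains true when heights are restricted to $[0,M]$ with $M>N$, and $q_k$ is replaced by $q_k^M$.
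\end{Lemma}
\proof
Fix the vertices $v=v_0,\ldots,v_k=v'$, and let $s_i$ be the sign of $x_{v_i}-x_{v_{i-1}}$. Sum over slots and average over strengths. By (\ref{turn}), an interior vertex contributes $A$ if the direction does not change there, $B\rho$ at a local maximum of height, and $B/\rho$ at a local minimum. The maxima outnumber the minima by $(s_1-s_k)/2$. Using (\ref{phat}), the result is exactly
\begin{equation}
\frac{\nu^{k-1}}{a\sqrt{vv'}}\,e_v(s_1)e_{v'}(-s_k)\prod_{i=1}^{k}ae^{-a|x_{v_i}-x_{v_{i-1}}|}\ \prod_{i=1}^{k-1}\frac{1+\theta s_is_{i+1}}{2}\ \prod_{i=1}^{k-1}\frac1{v_i}. \label{exact}
\end{equation}

The intervals $I_u=[x_u,x_u+1/u)$ are disjoint subsets of $[0,\infty)$. Replace each factor $1/v_i$ by integration of the $i$th height over $I_{v_i}$. This preserves the directions, and changes (\ref{exact}) by a factor between $\exp(\pm2a\sum1/v_i)$. That factor is at most $ek$ in general, and is $1+O(kn^{-2/3})$ for young paths. The resulting integrals are disjoint parts of the integral defining $Q_k$, which proves (a) and (b).

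In (c), the part of the integral that is missed, or wrongly included, has some $X_i$ with $0<i<k$ in one of three situations:
\begin{itemize}
\item it exceeds $\frac14\log n$;
\item it is within $n^{-2/3}$ of $M$ or of an earlier $X_j$;
\item it is below $\frac14\log n$ and lies in a gap between the intervals, or in some $I_u$ with $u\in F$.
\end{itemize}
The last set has length $O(n^{-2/3})$. Each step has density at most $a$, so by (\ref{high}) these events have probability $O(n^{-c_1})$. The final step contributes a factor at most $a$. \qed

Fix a sequence $t=t_n+O(1)$. Constants may depend on the bound for $|t-t_n|$. In the next lemma $v,v'\in F$ carry given numbers $L(v),L(v')\ge0$, so that $\omega$ and $\omega_*$ are defined for them. All other vertices of the paths lie outside $F$.

\begin{Lemma}\label{Lconnect}
For large $n$ and all $j\ge0$ the following hold.\\
(a) Summing over young paths $\pi$ from $v$ to $v'$ with $k\ge t_n/(2\mu)-j$ edges,
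\[ \sum_\pi\Ex_Fw(\pi)\ \Pr\bigl(L(v)+S_k+L(v')\le t\bigr)\le C(1+j)^{3/2}\omega(v)\omega(v'). \]
(b) Summing over young paths $\pi=(v,v_1,\ldots,v_j)$, with $L(v_j)$ equal to $L(v)$ plus the length of $\pi$,
\[ \sum_\pi\Ex_F\bigl[w(\pi)\,\omega_*(v_j)\bigr]\le Ce^{-2\gamma j}\omega_*(v). \]
\end{Lemma}
\proof
We have $(vv')^{-1/2}=e^{(x_v+x_{v'})/2}/n$. By Lemmas \ref{Lsum}(b) and \ref{Lwalk}(a), the sum in (a) is at most
\[ C\omega(v)\omega(v')\,\frac{e^{\lambda t}}{n}\sum_kk^{-3/2}R_k\bigl(t-L(v)-L(v')\bigr). \]
Now use $e^{\lambda t}\le Cn(\log n)^{3/2}$, the inequality $k(1+j)\ge k+j\ge t_n/(2\mu)$, and Lemma \ref{Lren}(a).

For (b) with $j\ge1$, use (\ref{exact}) with $v'=v_j$, and write $(vv_j)^{-1/2}=v_j^{-1}e^{-(x_{v_j}-x_v)/2}$. Replace this last factor $1/v_j$ by an integral as well. After averaging over $Y_{v_j}$ and the lengths, the sum is at most
\[ C\omega_*(v)\,\bigl(\nu\Ex e^{-(1+\eta)\lambda\xi}\bigr)^j\,\max_{s_1}\Ex e^{\eta(X_j-X_0)}. \]
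Apply (\ref{mgf}) and the definition of $\gamma$. \qed

\subsection{The conditioned mean number of routes}

Fix $y\in\mathbb R$ and $b>0$. Say that a route from $o$ to $o'$ has {\em class} I if it has at most $t_n/\mu+y\sqrt{\sigma^2t_n/\mu^3}$ edges and all its heights are at most $b\sigma_0\sqrt{t_n/\mu}$. Otherwise it has class II.

Take two sequences $t^{\rm I},t^{\rm II}=t_n+O(1)$, and let $t$ be the larger. A route is {\em accepted} if its length is at most the threshold for its class. In the arithmetic case we take $t^{\rm I}=t^{\rm II}$ to be an integer, so the classes play no part. With $p_0=\Phi(y)\Theta(b)$, put
\[ \Lambda_n=c\left(p_0e^{\lambda(t^{\rm I}-t_n)}+(1-p_0)e^{\lambda(t^{\rm II}-t_n)}\right). \]
Both theorems will follow from the next result.

\begin{Proposition}\label{Pvoid}
$\Pr(\text{there is no accepted route})-\Ex\exp(-\Lambda_nWW')\to0$.
\end{Proposition}

Let $\Pi$ be the set of regular links from $\partial$ to $\partial'$. Each $\pi\in\Pi$ extends through the two trees to a unique path from $o$ to $o'$. We call $\pi$ accepted if that path meets the length threshold for its class.

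\begin{Lemma}\label{Lreg}
With probability tending to $1$, every route of length at most $t$ is the extension of a link in $\Pi$.
\end{Lemma}
\proof
By Lemma \ref{Llocal}(a) we may work on $\Omega_n\cap\CC_N$. Cutting a route at the vertices of $\BB$ divides it into tree edges and links. So it suffices to exclude irregular links of length at most $t$, and all links of length at most $t/2$.

By (\ref{crude}), the conditional mean number of links of the first kind is bounded by a function of $\BB$ and the strengths. By Lemma \ref{Lsum}(a) and $q_k\le a$, its $\Ex_*$-mean is at most
\[ O(e^{\lambda t}/n)\sum_kk\,e^{O(k^{2/3}\log\log n)}R_k(t)\,\eps_k. \]
Here $\eps_k=1$ for $k$ outside $[t_n/(2\mu),2t_n/\mu]$. For $k$ inside this range an irregular link must exceed height $\frac13\log n$, so $\eps_k=O(n^{-c_1})$ by (\ref{high}). By Lemma \ref{Lren}(b), the whole expression is at most $n^{-c_1+o(1)}$.

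For links of the second kind, replace $t$ by $t/2$ and $\eps_k$ by $1$. This gives the bound $n^{-1/2+o(1)}$. By Markov's inequality and Lemma \ref{Llocal}(b), both conditional means tend to $0$ in probability. \qed

For $\pi\in\Pi$, let $P^0_\pi$ be $w(\pi)$ times the probability, over fresh lengths on its edges, that $\pi$ is accepted.

\begin{Proposition}\label{Pmean}
On $\CC_N$ we have $\Ex_*\sum_{\pi\in\Pi}P_\pi^0=\Lambda_nW_rW'_r+o(1)$.
\end{Proposition}
\proof
Fix $u\in\partial$, $u'\in\partial'$ and $t'\in\{t^{\rm I},t^{\rm II}\}$, and put $\ell=L(u)+L(u')$. By Lemma \ref{Lsum}(c), the regular links from $u$ to $u'$ of length at most $t'-\ell$ have mean total weight
\[
\frac{e^{\lambda(t'-\ell)}e^{(x_u+x_{u'})/2}}{a\nu n}\sum_{t_n/(2\mu)\le k\le2t_n/\mu}R_k(t'-\ell)\sum_{s,s'}e_u(s)e_{u'}(s')q_k(x_u,s;x_{u'},s')+o(1).
\]
By Lemma \ref{Lren}(b), only $k=(1+o(1))(\log n)/(\lambda\mu)$ contribute. Also $e^{\lambda t_n}=n(\log n)^{3/2}$. So Lemmas \ref{Lwalk}(b) and \ref{Lren}(a) show that the display equals
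\[ c\,e^{\lambda(t'-t_n)}\ e^{-\lambda L(u)}h[u]\ e^{-\lambda L(u')}h[u']+o(1). \]
In the non-arithmetic case, restricting to class I multiplies this by $\Phi(y)\Theta(b)$, by Lemmas \ref{Lren}(c) and \ref{Lwalk}(c). Class II follows by subtraction. Now sum over $u$ and $u'$. \qed

\subsection{Truncation}\label{sec-trunc}

Let $\pi=(v_0,\ldots,v_k)\in\Pi$. Define $\omega(v_j)$ by measuring $L(v_j)$ from $o$ along the extension of $\pi$. Define $\omega'(v_j)$ in the same way, measuring from $o'$. Call $\pi$ {\em good} if all its strengths are at most $\log^2n$ and
\begin{equation}
\omega(v_j)\le e^{-\gamma(r+j)},\qquad\omega'(v_{k-j})\le e^{-\gamma(r+j)},\qquad0\le j<k. \label{good}
\end{equation}
Informally, no vertex of a good link is likely to lead to a second short route. Define $P_\pi$ like $P_\pi^0$, with ``accepted and good'' in place of ``accepted''. Put
\[
\Delta=e^{\gamma r}\bigl(Z_r\bW'_r+Z'_r\bW_r\bigr)+e^{-\gamma r}\,\bW_r\bW'_r\bigl(1+\bW_r+\bW'_r\bigr).
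\]

\begin{Lemma}\label{Ltrunc}
On $\CC_N$ we have $\Ex_*\sum_{\pi\in\Pi}(P_\pi^0-P_\pi)\le C\Delta+o(1)$.
\end{Lemma}
\proof
Requiring a given interior strength to exceed $\log^2n$ multiplies $\Ex_*w(\pi)$ by $O(1/n)$. There are $O(\log n)$ interior vertices, so such links contribute $o(1)$.

Suppose the first inequality of (\ref{good}) fails at $j$. Fix the first $j$ edges with their strengths and lengths, and sum over the rest of the link by Lemma \ref{Lconnect}(a). This gives a factor at most $C(1+j)^{3/2}\omega(v_j)\bW'_r$. Because the inequality fails,
\[ \omega(v_j)\le e^{\eta\gamma(r+j)}\omega(v_j)^{1+\eta}\le Ce^{\gamma(r+j)}\omega_*(v_j). \]
Next sum over the first $j$ edges by Lemma \ref{Lconnect}(b), and then over $v_0\in\partial$. The result is at most $C(1+j)^{3/2}e^{-\gamma j}\,e^{\gamma r}Z_r\bW'_r$, which is summable in $j$. The other end is symmetric. \qed

For $\pi\ne\pi'$, put $P_{\pi,\pi'}=0$ if the two links assign different targets to one slot. Otherwise let $P_{\pi,\pi'}$ be the product of $\hat p$ over the edges of their union, times the probability, over fresh lengths on those edges, that both links are accepted and good. Define the following sums over ordered pairs in $\Pi$:
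\begin{align*}
\Sigma_1&=\textstyle\sum P_\pi P_{\pi'}&&\text{over pairs with a common interior vertex, including }\pi=\pi';\\
\Sigma_2&=\textstyle\sum P_\pi P_{\pi'}&&\text{over pairs with a common end but no common interior vertex};\\
\Sigma_3&=\textstyle\sum P_{\pi,\pi'}&&\text{over pairs }\pi\ne\pi'\text{ with a common interior vertex}.
\end{align*}

\begin{Proposition}\label{Poverlap}
On $\CC_N$ we have $\Ex_*(\Sigma_1+\Sigma_2+\Sigma_3)\le C\Delta+o(1)$.
\end{Proposition}
The proof is in section \ref{sec-overlap}.

\subsection{Completing the proofs of Theorems \ref{T1} and \ref{T2}}

We use the Chen--Stein bound \cite[Theorem 1]{AGG}. Suppose each member $I_i$ of a finite family of indicators is independent of the collection of those outside a set $\mathcal U_i\ni i$. Then
\begin{equation}
\Bigl|\Pr\Bigl(\sum_iI_i=0\Bigr)-e^{-\sum_i\Ex I_i}\Bigr|\le\sum_i\sum_{j\in\mathcal U_i}\Ex I_i\,\Ex I_j+\sum_i\sum_{j\in\mathcal U_i\setminus\{i\}}\Ex I_iI_j. \label{stein}
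\end{equation}

\noindent{\bf Proof of Proposition \ref{Pvoid}.}
Call a random variable {\em negligible} if it tends to $0$ in probability as $n\to\infty$ and then $r\to\infty$. By Lemmas \ref{Llocal}(a) and \ref{Ltree}, $\Delta$ is negligible. Let $T\ge0$ be a function of $\BB$ and the strengths that satisfies $\Ex_*T\le C\Delta+o(1)$ on each $\CC_N$. Then $T$ is negligible too, by Markov's inequality and Lemma \ref{Llocal}(a),(b).

This applies to $\sum(P^0_\pi-P_\pi)$ and to $\Sigma_1,\Sigma_2,\Sigma_3$. It also applies to $(\sum P_\pi-\Ex_*\sum P_\pi)^2$. Indeed, given $\BB$, the quantity $P_\pi$ depends only on the interior strengths of $\pi$, so this square has $\Ex_*$-mean at most $\Ex_*\Sigma_1$. With Proposition \ref{Pmean} and Lemma \ref{Ltrunc}, it follows that
\begin{equation}
\sum_{\pi\in\Pi}P_\pi-\Lambda_nW_rW'_r\quad\text{is negligible.} \label{conc}
\end{equation}

Let $I_\pi$ indicate that $\pi$ is present, accepted and good. Condition on $\GG$ and $\BB$, and work on $\Omega_n\cap\CC_N$. Then $I_\pi$ has mean $(1+o(1))P_\pi$ and depends only on the slots of $\pi$. So (\ref{stein}) applies, with $\mathcal U_\pi$ the set of links that share a vertex with $\pi$. Two links that share only ends are either independent or incompatible. Hence the right side of (\ref{stein}) is at most $(1+o(1))(\Sigma_1+2\Sigma_2+\Sigma_3)$.

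The conditional probability that some link in $\Pi$ is present and accepted but not good is at most $(1+o(1))\sum(P_\pi^0-P_\pi)$. Combining these facts with Lemma \ref{Lreg} and (\ref{conc}), we see that
\[ \Pr(\text{no accepted route}\mid\GG,\BB)-\exp(-\Lambda_nW_rW_r') \]
is negligible. Take expectations. Since $\Lambda_n$ is bounded, Lemma \ref{Llocal}(a) and the convergence $W_r\to W$ in the tree finish the proof. \qed

\noindent{\bf Proof of Theorem \ref{T1}.}
Taking $t^{\rm I}=t^{\rm II}$ gives the assertion uniformly for $t-t_n$ in any bounded set. Both terms in the theorem are monotone in $t$. Since $0<WW'<\infty$, the second term tends to $1$ as $t-t_n\to-\infty$ and to $0$ as $t-t_n\to\infty$. So the convergence is uniform over all $t$. \qed

\noindent{\bf Proof of Theorem \ref{T2}.}
Let $D^{\rm I}$ and $D^{\rm II}$ be the least lengths of routes in the two classes. Proposition \ref{Pvoid} says that $(D^{\rm I}-t_n,D^{\rm II}-t_n)$ converges in distribution. Given $W$ and $W'$, the limits are the first points of independent Poisson processes with cumulative intensities $p_0cWW'e^{\lambda s}$ and $(1-p_0)cWW'e^{\lambda s}$. They are a.s.\ distinct. The first is the smaller with probability $p_0$, independently of the value of the minimum. Hence
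\[ \Pr(D_n\le t_n+s,\ \text{the chosen route has class I})\to\Phi(y)\Theta(b)\left(1-\Ex e^{-cWW'e^{\lambda s}}\right). \]
This is the asserted joint distribution function. \qed

\section{The overlap estimate}\label{sec-overlap}

It remains to prove Proposition \ref{Poverlap}. Lemma \ref{Lconnect}(a) with $j=0$ gives $\Ex_*\sum P_\pi\le C\bW_r\bW'_r$. So we may fix a link $\pi=(v_0,\ldots,v_k)\in\Pi$, with strengths and lengths that make it good, and sum over $\pi'$. Let $F$ consist of the vertices of $\BB$ and of $\pi$. It suffices to show that in each $\Sigma_i$ the additional factor, summed over $\pi'$ and averaged by $\Ex_F$, is at most
\begin{equation}
Ce^{-\gamma r}\bigl(1+\bW_r+\bW'_r\bigr)+o(1), \label{goal}
\end{equation}
uniformly in $\pi$. About $\pi'$ we use only that it is regular and that its extension has length at most $t$.

Cut $\pi'$ at every vertex that it shares with $\pi$. In $\Sigma_3$ some pieces may be edges of $\pi$, with the same slot, and these add no factor. Call all other pieces {\em detours}. In $\Sigma_1$ and $\Sigma_2$ every piece counts as a detour. Each detour contributes its weight and has fresh lengths. The interiors of the detours are disjoint from each other and from $F$, so the $\Ex_F$-mean of the product of their weights factorizes. Let $d\ge1$ be the number of detours. In $\Sigma_1$ we have $d\ge2$, and in $\Sigma_2$ we have $d=1$.

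\subsection{One detour}

If $d=1$, then $\pi'$ consists of the first $j$ edges of $\pi$, a detour, and the last $j'$ edges of $\pi$, where $0\le j,j'<k$. When $j=0$ the detour may start at any vertex of $\partial$, and when $j'=0$ it may end at any vertex of $\partial'$. The detour is young and has at least $t_n/(2\mu)-j-j'$ edges. By Lemma \ref{Lconnect}(a), the detours with given ends $v,v'$ contribute at most
\[ C(1+j+j')^{3/2}\,\omega(v)\,\omega'(v'). \]

The two links meet, so either $v=v_j$ or $v'=v_{k-j'}$. Suppose the former. Then $\omega(v)\le e^{-\gamma(r+j)}$ by (\ref{good}). If $j'\ge1$, then also $\omega'(v')\le e^{-\gamma j'}$. If $j'=0$, then $\omega'(v')$ sums over $\partial'$ to $\bW'_r$. Summing over $j$ and $j'$ gives at most $Ce^{-\gamma r}(1+\bW'_r)$. The other case is symmetric, and together they give the first term of (\ref{goal}).

\subsection{Several detours}

Fix $d\ge2$. Since $F$ has $O(\log n)$ vertices, there are $(O(\log n))^{2d}$ choices for the ordered list of ends of the detours. This list determines the shared stretches, because they are subpaths of $\pi$. There are $(O(\log n))^d$ choices for the numbers $k_1,\ldots,k_d$ of edges in the detours.

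Each end is a vertex at least $n^{2/3}$ with strength at most $\log^2n$. So by Lemma \ref{Lsum}(b) and $q_k\le a$, the possible $i$th detours have mean total weight $O(\nu^{k_i}n^{-2/3}\log^4n)$. Their lengths must sum to at most $t$, and
\[ \nu^{k_1+\cdots+k_d}\,\Pr(S_{k_1+\cdots+k_d}\le t)\le e^{\lambda t}. \]
The total contribution is therefore at most
\[ e^{\lambda t}\sum_{d\ge2}\left(O(n^{-2/3}\log^7n)\right)^d=n^{-1/3+o(1)}. \]
This proves (\ref{goal}), and with it Proposition \ref{Poverlap}. \qed

\section{Further discussion}

Nothing in this section is claimed as proved.

\subsection{Edge flows}

In the complete graph, a flow of volume $1/n$ between each pair of vertices puts a load of order $\log n$ on a typical short edge \cite{AB}. Theorem \ref{T2} suggests different behavior here. A random walk excursion spends only $O(1)$ steps at bounded height, and typical edges have bounded height. So we expect a typical edge to carry a load of order $1$, with most of the total load carried at heights of order $\sqrt{\log n}$.

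\subsection{Other attachment rules, and the diameter}

The attachment rule entered the proof only through the urn representation and Lemma \ref{LK}. We expect the same results for the variants that allow loops or use a different initial graph. At $\delta=0$ the rate $a$ vanishes and the walk of section \ref{sec-walk} does not exist, so that case needs a different analysis. The second term of the diameter is not determined here. It should involve the lower tail of $W$ as well as the ballot factor.

\end{document}
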